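# Shtukas, central values and root numbers for strongly tempered models

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $F$ be the function field of a smooth projective geometrically connected curve $C$ over $k=\mathbb F_q$, of characteristic $p$. Let $\mathbb A$ be its ring of adeles and $\psi$ a non-trivial character of $F\backslash\mathbb A$. Consider a connected reductive group $G$ over $F$, a parabolic subgroup $Q=MU$, a connected reductive subgroup $H_0\subset M$ and an $H_0$-invariant homomorphism $\xi:U\to\mathbb G_a$. Put $H=H_0U$ and extend $\xi$ trivially on $H_0$. The period of a cusp form $\varphi$ is

$$\mathcal P(\varphi)=\int_{H(F)\backslash H(\mathbb A)}\varphi(h)\,\psi(\xi(h))^{-1}\,dh .$$

We call such a datum, together with a cocharacter $\mu$ of $H_0$, a *model* when it satisfies the conditions of 1.2. The main conditions are numerical: an inequality expressing strong temperedness, and an equality of dimensions for $\mu$. The cocharacter $\mu$ determines an irreducible representation $r$ of ${}^LG$. For odd $p$, the following are models, on all their pure inner forms (see 1.3):

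- the Bessel models of Gan, Gross and Prasad for unitary and special orthogonal groups, and their analogues for general spin groups, with $r$ the tensor product representation;
- the strongly tempered models of Wan and Zhang [WZ1], taken modulo the centre. They include the Ginzburg–Rallis models, with $r=\wedge^3$, and the models on $PGSp_{10}$, $PGSO_{12}$ and $E_7$, with $r$ of dimension $32$, $32$ and $56$.

In all these cases one expects that the period is governed by $L(1/2,r)$, and that the corresponding local branching problem is governed by the root numbers of $r$ ([GGP], [SV], [WZ1], [WZ2]). For Bessel models over $p$-adic fields, the local statement is due to Waldspurger [Wa] and Beuzart-Plessis [B]. Their proofs reach the root number by twisted endoscopic transfer to general linear groups, which is not available for a group such as $E_7$. The purpose of this article is to relate periods to $L$-values and root numbers by one argument that applies to every model.

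V. Lafforgue [L1] decomposes the space of cusp forms with central character of finite order into subspaces $\mathfrak H_\sigma$, indexed by semisimple parameters $\sigma:\mathrm{Gal}(F^s/F)\to{}^LG$. We say that $\sigma$ is *tempered* if it is pure of weight $0$ in a faithful representation. Let $S_\sigma^\circ$ be the neutral component of its centralizer. We say that $\sigma$ is *discrete* if $S_\sigma^\circ$ is central. Discrete tempered parameters play the role of the generic global parameters of [GGP]. Write $r_\sigma=r\circ\sigma$, and let $r_\sigma^\circ$ be the subrepresentation fixed by $S_\sigma^\circ$.

**Theorem 1.** *Consider a model over $F$ and a tempered parameter $\sigma$. If $\mathcal P$ is not identically zero on $\mathfrak H_\sigma$, then $L(1/2,r_\sigma^\circ)\neq0$. If moreover $\sigma$ is discrete, then*
$$L(1/2,r_\sigma)\neq 0 .$$

There is no condition on the ramification, and $G$ need not be quasi-split. For Bessel models, this is one implication of the global Gan–Gross–Prasad conjecture over function fields.

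Theorem 1 has a local consequence. Suppose that $p$ is odd and let $G$ be one of the split adjoint groups

$$PGL_6,\quad PGSp_{10},\quad PGSO_{12},\quad E_7,\quad PGSp_6\times PGL_2,\quad PGSO_8\times PGL_2,$$

with its Wan–Zhang model. Here $H_0=PGL_2$, so a quaternion algebra $D$ over $K=k((t))$ defines pure inner forms $H_D\subset G_D$. Genestier and Lafforgue [GL] attach a semisimple parameter $\sigma_\pi$ to every irreducible representation $\pi$ of $G_D(K)$. Put $\epsilon(\pi)=\gamma(1/2,r\circ\sigma_\pi,\psi_K)$. This is a sign, independent of the non-trivial additive character $\psi_K$. It is the root number of any Weil–Deligne representation that is pure of weight $0$ and has semisimplification $r\circ\sigma_\pi$.

**Theorem 2.** *Let $\pi$ be an irreducible supercuspidal representation of $G_D(K)$ such that $\mathrm{Hom}_{H_D(K)}(\pi,\psi_K\circ\xi)\neq0$. Then $\epsilon(\pi)=1$ if $D$ is split, and $\epsilon(\pi)=-1$ otherwise.*

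Thus the root number determines the inner form on which a distinguished supercuspidal representation can live, as the epsilon dichotomy conjecture of [WZ2] predicts. We do not prove the converse of Theorem 1, nor the existence of a distinguished member in each local packet. Our arguments are confined to positive characteristic.

Over number fields, the global conjecture for unitary Bessel periods is a theorem ([BCZ], [BC]). The implication of Theorem 1 is proved for orthogonal groups in [JZ], and for the split Ginzburg–Rallis model in [PWZ]. Each of these proofs uses a relative trace formula, an integral representation or a residual Eisenstein series adapted to the case at hand. To my knowledge, no such implication was available for the $E_7$ model over any global field. Locally, in characteristic zero, the results of [W] and [WZ2] proceed by reduction to smaller models and leave aside the discrete packets with a single element.

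Here is the idea of the proof. The subgroup $\ker\xi\subset H$ defines a cycle on the stack of $G$-shtukas with two legs, of types $\mu$ and $-\mu$. This stack has two small resolutions, one for each order of the legs, and so we obtain two cycle classes $z_1$ and $z_2$. They agree where the legs are distinct. We show that their difference, which lives on the diagonal, is a non-zero multiple of the period. On the other hand, a partial Frobenius morphism carries one class to the other. If the period is non-zero, the two facts together prevent $q^{1/2}$ from being a Frobenius eigenvalue on $H^1$ of $r_\sigma^\circ$.

The first section defines models and treats the examples. The second computes the difference of the two classes in the affine Grassmannian. The third recalls what we need about the cohomology of shtukas and draws two consequences. The cycles are constructed in the fourth section. Theorems 1 and 2 are proved in the fifth and sixth.

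The method owes much to earlier work. The relation between special cycles on shtukas and $L$-functions goes back to Yun and Zhang [YZ]. The closest predecessor is the work of Liu and Wang [LW]. For split groups, smooth affine varieties and no ramification, they realize the $L$-observables of [BZSV] as a Clifford algebra acting on geometric periods. Our formula for $z_1-z_2$ is a two-legged form of their Clifford relation. We prove it directly with algebraic cycles, which allows arbitrary level, non-split groups and non-reductive $H$. The way we use it is analogous to the first reciprocity law of [BD]. Lemma 3.2.1 adapts an argument of Drinfeld and Lafforgue–Zhu [LZ], and the passage from Theorem 1 to Theorem 2 follows the strategy of Prasad [P].

## 1. Groups, models, notation

### 1.1 General notation

Fix a prime $\ell\neq p$ and an isomorphism $\Lambda=\overline{\mathbb Q}_\ell\simeq\mathbb C$. Weights and $q^{1/2}$ refer to this isomorphism. Cohomology is always taken after base change to $\bar k$, and we omit Tate twists that play no role. We use the same letter for a complex $\mathcal K$ and for its pullbacks. Elements of

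$$H^i_c(A,\mathcal K)^*=\mathrm{Hom}(\mathcal K,\omega_A[-i])$$

are called Borel–Moore classes. They can be pushed forward by proper maps and pulled back by smooth maps.

For a smooth affine group $L$, we denote by $\mathfrak l$ its Lie algebra and by $\mathrm{Gr}_L$ its affine Grassmannian. Suppose that $L$ is reductive and that $\lambda$ is a cocharacter, with weight spaces $\mathfrak l_n$. We put

$$d^L(\lambda)=\sum_{n>0}n\dim\mathfrak l_n .$$

This is the dimension of the Schubert cell $\mathrm{Gr}_L^\lambda$. We write $\mathrm{IC}_\lambda$ for the intersection complex of its closure.

### 1.2 Models

Let $G$, $Q=MU$, $H_0$ and $\xi$ be as in the introduction. The case $Q=G$ is allowed. Let $U_1$ be the quotient of $U$ by the root groups of $Q$-level at least $2$. It is a representation of $M$. Let $\mu$ be a cocharacter of $H_0$ over $F^s$. We make the following assumptions.

- **(H0)** Over $F^s$, the datum is obtained by base change from $\bar k$. The group $H_0$ acts on $\mathfrak u$ with determinant $1$. The homomorphism $\xi$ comes from a linear form on $U_1$ whose $M$-translates span $U_1^*$.
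- **(H1)** We have $d^M(\lambda)>2d^{H_0}(\lambda)$ for every non-zero cocharacter $\lambda$ of $H_0$ over $F^s$.
- **(H2)** The cocharacter $\mu$ is minuscule for $G$, and $d^M(\mu)=2e_0+1$, where $e_0=d^{H_0}(\mu)$. The normal bundle $\mathcal N$ of the flag variety $\mathrm{Gr}^\mu_{H_0}$ in $\mathrm{Gr}^\mu_M$ satisfies $\int c_{e_0}(\mathcal N)\neq0$.
- **(H3)** The $H_0$-conjugacy class and the $G$-conjugacy class of $\mu$ have the same field of definition $E$. The $F$-rational characters of $G$ are trivial on $H_0$. The group $H_0$ satisfies the Hasse principle for torsors.

Let $V_\mu$ be the irreducible representation of $\widehat G$ with extreme weight $\mu$. Extend it to $\widehat G\rtimes\mathrm{Gal}(F^s/E)$ so that the Galois group fixes the highest weight vectors. We define $r$ to be the induced representation of ${}^LG$. It is irreducible. By (H3), the connected centre of ${}^LG$ acts trivially on it. Hence $r_\sigma^\circ=r_\sigma$ when $\sigma$ is discrete.

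Put $H'=\ker(\xi:H\to\mathbb G_a)$ and $X=G/H'$. The group $H'$ is smooth, connected and unimodular, and it satisfies the Hasse principle.

The variety $X$ is quasi-affine. This is clear if $Q=G$. Otherwise let $Q_1\subset Q$ be the kernel of the determinant of $\mathfrak u$. Then $G/Q_1$ is the $\mathbb G_m$-torsor of the canonical bundle of $G/Q$, so it is quasi-affine. The map $X\to G/Q_1$ is affine, because $Q_1/H'$ is closed in $Q/H'$, which is a $\mathbb G_a$-torsor over the affine variety $M/H_0$.

Grade the Lie algebras by $\mu$. By (H0) we have $\dim\mathfrak u_1=\dim\mathfrak u_{-1}$. Since $\xi$ is $\mu$-invariant, we also have $\mathfrak h'_{\pm1}=\mathfrak h_{\pm1}$. Put $d=d^G(\mu)$ and $e=\dim\mathfrak h'_1=\dim\mathfrak h'_{-1}$. Then

$$(1)\qquad d=2e+1 .$$

### 1.3 Examples

In this paragraph $p$ is odd. In each example, $U_1$ is geometrically a sum of pairwise non-isomorphic irreducible $M$-modules, and $\xi$ is non-zero on each of them. This gives the spanning condition. The other parts of (H0) and (H3) are standard, so we record only the numerical conditions.

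- **Unitary Bessel models.** Let $W\subset V$ be hermitian spaces as in [GGP], with $m=\dim W\geq1$. Take $G=U(V)\times U(W)$ and $H_0=U(W)$. Up to a torus, $M$ is $U_{m+1}\times U_m$. We have $d^M(\lambda)-2d^{H_0}(\lambda)=\sum|\lambda_i|$. For $\mu=(1,0,\dots,0)$, the flag varieties are $\mathbb P^{m-1}\subset\mathbb P^m\times\mathbb P^{m-1}$, and $\int c_{m-1}(\mathcal N)=\binom{m+1}{2}$. The $L$-function of $r$ is the Rankin–Selberg $L$-function over the quadratic extension.

- **Orthogonal and spin Bessel models.** Take $G=SO(V)\times SO(W)$, or $G=(GSpin(V)\times GSpin(W))/\mathbb G_m$, and $H_0=SO(W)$. We suppose that $m=\dim W\geq2$ and that $W$ is not a hyperbolic plane. Again $d^M(\lambda)-2d^{H_0}(\lambda)=\sum|\lambda_i|$. For $\mu=(1,0,\dots,0)$, the variety $\mathcal B=\mathrm{Gr}_{H_0}^\mu$ is a quadric of dimension $m-2$ (a point if $m=2$), and $[\mathcal N]=[T\mathcal B]+[\mathcal O(1)]$. Both summands are globally generated, so $\int c_{m-2}(\mathcal N)\geq\chi(\mathcal B)>0$.

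- **Models of trilinear type.** These are the models on the six groups of Theorem 2 and on $PGU_6$. The group $M$ is of type $A_1^3$, with simple roots $\alpha_1,\alpha_2,\alpha_3$, and $H_0$ is a form of the diagonal $PGL_2$. Thus $d^M=3d^{H_0}$. The cocharacter $\mu=\frac12(\alpha_1^\vee+\alpha_2^\vee+\alpha_3^\vee)$ is minuscule for $G$. The flag varieties are $\mathbb P^1\subset(\mathbb P^1)^3$, and $\int c_1(\mathcal N)=4$.

- **The model on $PGSp_6\times PGSp_4$.** Here $Q=G$ and $H_0=G(Sp_4\times Sp_2)/\mathbb G_m$. For $\lambda=(a,b;c)$ with non-negative entries, $d^G(\lambda)-2d^{H_0}(\lambda)=2\max(a,c)+2\max(b,c)-2c$. For the Siegel cocharacter, $d=9$, $e=4$ and $\int c_4(\mathcal N)=16$.

- **The models on $PGL_4\times PGL_2$ and $PGU_4\times PGU_2$.** We take $Q=G$, and for $H_0$ the derived group of the subgroup in [WZ1]. It is a form of $(SL_2\times SL_2)/\mu_2$, and its period is non-zero as soon as the period of [WZ1] is. For $\lambda=(a,b)$ with non-negative entries, $d^G(\lambda)-2d^{H_0}(\lambda)=4\max(a,b)-2b$. For $\mu=(\frac12,\frac12)$, we have $d=5$, $e=2$ and $\int c_2(\mathcal N)=6$. In these two cases $r=\wedge^2\otimes\mathrm{std}$ is only a summand of the representation considered in [WZ1].

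## 2. Cycles in the affine Grassmannian

### 2.1 A dimension estimate

In this paragraph the model is taken over $\bar k$. Since $X$ is quasi-affine, $\mathrm{Gr}_{H'}$ is locally closed in $\mathrm{Gr}_G$.

**Lemma 2.1.1.** *For every cocharacter $\nu\neq0$ of $G$, we have $\dim(\mathrm{Gr}_{H'}\cap\mathrm{Gr}_G^\nu)<d^G(\nu)/2$.*

*Proof.* Let $\mathrm{pr}:\mathrm{Gr}_Q\to\mathrm{Gr}_M$ be the projection. Choose a Borel subgroup inside $Q$, and let $S_\lambda$ be the corresponding semi-infinite orbits. By [MV, Theorem 3.2] (see also [NP]),

$$\dim(S_\lambda\cap\mathrm{Gr}_G^\nu)\leq d^G(\nu)/2+\langle\rho_G,\lambda\rangle .$$

Let $\lambda$ be a cocharacter of $H_0$, and $\lambda^+$ its $M$-dominant conjugate. By (H0), $\langle\rho_G,\lambda^+\rangle=d^M(\lambda)/2$. The orbit $S_{\lambda^+}$ contains the inverse image under $\mathrm{pr}$ of a dense open subset of $\mathrm{Gr}_M^\lambda$. The fibres of $\mathrm{Gr}_Q\cap\mathrm{Gr}_G^\nu$ over $\mathrm{Gr}_M^\lambda$ are all isomorphic, so they have dimension at most $(d^G(\nu)-d^M(\lambda))/2$. Therefore the part of $\mathrm{Gr}_{H'}\cap\mathrm{Gr}_G^\nu$ lying over $\mathrm{Gr}_{H_0}^\lambda$ has dimension at most

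$$d^G(\nu)/2+d^{H_0}(\lambda)-d^M(\lambda)/2 .$$

For $\lambda\neq0$, we conclude by (H1).

For $\lambda=0$, suppose that there is an irreducible component $A$ of dimension $d^G(\nu)/2$. It is a component of $\mathrm{Gr}_U\cap\mathrm{Gr}_G^\nu$, hence it is stable under the connected group $M$. The function $\mathrm{Res}\,\xi$ vanishes on $A$. By (H0), the residue of every linear form on $U_1$ then vanishes on $A$. So does the Whittaker function $S_0\to\mathbb G_a$, which is the sum of the residues of the simple root coordinates. But $A$ is also a component of $S_0\cap\mathrm{Gr}_G^\nu$. For $\nu\neq0$, the geometric Casselman–Shalika formula implies that the Whittaker function is non-constant on every such component ([FGV, Theorem 1 and §7.1], [NP]). This is a contradiction. ∎

On $\mathrm{Gr}_G^{\nu'}$, the complex $\mathrm{IC}_\nu$ lies in degrees at most $-d^G(\nu')$, with strict inequality if $\nu'\neq\nu$. Stratifying, we obtain for every closed $A\subset\mathrm{Gr}_{H'}$

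$$(1)\qquad H^i_c(A,\mathrm{IC}_\nu)=0\quad\text{for } i\geq0\text{ and }\nu\neq0 .$$

### 2.2 Two extensions of a cycle

Let $C^\circ\subset C$ be a dense affine open subset over which the model extends and is étale-locally constant. Let $\Delta$ be the diagonal of $(C^\circ)^2$.

Let $\mathrm{Gr}^\pm$ be the smooth projective $C^\circ$-scheme whose geometric fibres are the disjoint union of the $\mathrm{Gr}_G^{\pm\mu'}$, with $\mu'$ running over the Galois conjugates of the class of $\mu$. Let $O^\pm\subset\mathrm{Gr}^\pm$ be the union of the $H'$-orbits of the points $t^{\pm\mu'}$. These are also the orbits of the positive loop group of $H'$. They are smooth of relative dimension $e$.

Over $(C^\circ)^2$ we form the convolution spaces

$$\mathsf G_1=\mathrm{Gr}^+\tilde\times\,\mathrm{Gr}^-,\qquad \mathsf G_2=\mathrm{Gr}^-\tilde\times\,\mathrm{Gr}^+ .$$

In both, the modification of type $+$ takes place at $x_1$ and the modification of type $-$ at $x_2$. They have the same image $\mathsf G$ in the Beilinson–Drinfeld Grassmannian. The maps $m_i:\mathsf G_i\to\mathsf G$ are small, and they are isomorphisms away from $\Delta$. The identity away from $\Delta$ therefore extends uniquely to an identification

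$$m_{1*}\Lambda[2d](d)=m_{2*}\Lambda[2d](d)=:\mathcal S .$$

This is the Satake sheaf of $r\boxtimes r^*$ ([MV], [L1, §§1 and 12]). Its restriction to $\Delta$ is the Satake sheaf of $r\otimes r^*$. The summand supported on the unit section is the local system $(r\otimes r^*)^{\widehat G}$. We denote by $\mathrm{ev}$ the projection of $\mathcal S|_\Delta$ onto this summand, followed by the evaluation map to $\Lambda$.

Let $\mathsf Z$ be the closure of $(O^+\times O^-)|_{x_1\neq x_2}$ in $\mathsf G\cap\mathrm{Gr}_{H'}$. Let $\mathsf Z_i$ be the closure of the same set in $m_i^{-1}(\mathsf Z)$. These spaces have dimension $2e+2=d+1$. The fundamental class of $\mathsf Z_i$ is a Borel–Moore class

$$\mathsf z_i\in H_c^{2d+2}(m_i^{-1}(\mathsf Z))^*=H^2_c(\mathsf Z,\mathcal S)^* .$$

Since $H_c^3(\mathsf Z-\mathsf Z_\Delta,\mathcal S)=0$ for reasons of dimension, there is an exact sequence

$$(1)\qquad H^2_c(\mathsf Z-\mathsf Z_\Delta,\mathcal S)\to H^2_c(\mathsf Z,\mathcal S)\to H^2_c(\mathsf Z_\Delta,\mathcal S)\to0 .$$

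The classes $\mathsf z_1$ and $\mathsf z_2$ agree on the first term. Hence $\mathsf z_1-\mathsf z_2$ comes from a unique class $\mathsf a\in H^2_c(\mathsf Z_\Delta,\mathcal S)^*$.

**Proposition 2.2.1.** *There is a constant $c\neq0$ such that $\mathsf a$ is $c$ times the composite*
$$H^2_c(\mathsf Z_\Delta,\mathcal S)\xrightarrow{\ \mathrm{ev}\ }H^2_c(C^\circ,\Lambda)=\Lambda(-1).$$

By 2.1(1), we have $H^2_c(\mathsf Z_\Delta,\mathcal S)=H_c^2(C^\circ,(r\otimes r^*)^{\widehat G})$. The cycles are defined over $k$, so $\mathsf a$ is given by a $\pi_1(C^\circ)$-invariant linear form on $(r\otimes r^*)^{\widehat G}$. As $r$ is irreducible, this form is a multiple of the evaluation map. It remains to prove that $\mathsf a\neq0$.

The formation of $\mathsf a$ commutes with étale localization on the curve. We may therefore suppose that the model is constant over $\mathbb A^1_{\bar k}$, and keep only the components indexed by $(\mu,-\mu)$. Using translations, we may fix $x_2=0$. In the next two paragraphs all spaces lie over the $x_1$-line, so that $\dim\mathsf G_i=2d+1$ and $\dim\mathsf Z_i=d$. An index $0$ denotes the fibre at $x_1=0$. We must prove

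$$(2)\qquad \mathsf z_1\neq\mathsf z_2\quad\text{in }H^0_c(\mathsf Z,\mathcal S)^* .$$

### 2.3 The reductive case

Suppose that $Q=G$, so that $H'=H_0$. Then $\mathsf Z_1$ and $\mathsf Z_2$ are the convolution spaces for $H_0$. They are smooth and proper over $\mathbb A^1$.

Let $\mathbb G_m$ act by dilations of the curve. The equivariant fundamental classes agree away from $x_1=0$, so their difference comes from $\mathrm{Hom}_{\mathbb G_m}(\mathcal S,\omega_{\mathsf Z_0})$. By 2.1(1), we have $\mathrm{Hom}(\mathcal S,\omega_{\mathsf Z_0}[-i])=0$ for $i>0$. Hence the equivariant group injects into $\mathrm{Hom}(\mathcal S,\omega_{\mathsf Z_0})$. It follows that if $\mathsf z_1=\mathsf z_2$, then the equivariant classes are equal too. We shall distinguish them by pairing with a compactly supported class on $\mathsf G$.

Let $1\in\mathsf G_0$ be the trivial modification, and put $E_i=m_i^{-1}(1)$. Thus $E_1\simeq\mathrm{Gr}_G^\mu$ and $E_2\simeq\mathrm{Gr}_G^{-\mu}$, and each is a section of the first projection of $\mathsf G_{i,0}$. Both classes $[E_i]$ generate the line

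$$H^2_{\{1\}}(\mathsf G,\mathcal S)=H^{2d+2}_{E_i}(\mathsf G_i).$$

The same is true equivariantly for any torus that acts. We claim that

$$(1)\qquad [E_1]=-[E_2].$$

Write $[E_1]=u[E_2]$, and let $T$ be a maximal torus of $G$ containing the image of $\mu$. Cup product with the class of the origin of $\mathbb A^1$ identifies $H^0_{\{1\},T}(\mathsf G_0,\mathcal S)$ with the above line. So the same relation holds for the classes of the $E_i$ in $H_T^{2d}(\mathsf G_{i,0})=H^0_T(\mathsf G_0,\mathcal S)$.

By smooth and proper base change, this group is the cohomology of a nearby fibre $\mathrm{Gr}_G^\mu\times\mathrm{Gr}_G^{-\mu}$, and the identification does not depend on $i$. Restrict to the $T$-fixed section $(t^\mu,t^{-\mu})$, which extends to each $\mathsf G_i$ and meets $E_i$. We obtain the Euler classes of the normal spaces to $E_1$ and $E_2$ in the special fibres. As $T$-modules these are $\mathfrak g_{-1}$ and $\mathfrak g_1$. Hence $u=(-1)^d$, and (1) follows from 1.2(1).

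The varieties $\mathsf Z_1$ and $E_1$ meet cleanly along $\mathcal B_1=\mathrm{Gr}_{H_0}^\mu$. The excess bundle is homogeneous of rank $e+1$, with fibre $t^{-1}(\mathfrak g/\mathfrak h_0)_{-1}$. The normal bundle $\mathcal N_1=\mathcal N$ of (H2) has fibre $(\mathfrak g/\mathfrak h_0)_1$, which has the opposite torus weights. Let $\hbar\in H^2_{\mathbb G_m}(\mathrm{pt})$ be the weight of $t^{-1}$. The excess intersection formula, together with the same calculation for $-\mu$, gives

$$(2)\qquad \langle\mathsf z_i,[E_i]\rangle=(-1)^e\,\hbar\int_{\mathcal B_i}c_e(\mathcal N_i)\qquad(i=1,2).$$

Here $\mathcal N_2$ is the normal bundle of $\mathcal B_2=\mathrm{Gr}_{H_0}^{-\mu}$ in $\mathrm{Gr}_G^{-\mu}$. Both $\mathcal N_i$ are globally generated, so both integrals are non-negative. The first is positive by (H2). By (1) and (2),

$$\langle\mathsf z_1-\mathsf z_2,[E_1]\rangle=\langle\mathsf z_1,[E_1]\rangle+\langle\mathsf z_2,[E_2]\rangle\neq0 .$$

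This proves 2.2(2) when $Q=G$.

### 2.4 The general case

We use an exponent $M$ for the objects attached to $(M,H_0,\mu)$. By 2.3, we have $\mathsf z_1^M\neq\mathsf z_2^M$. We shall recover $\mathsf z_i^M$ from $\mathsf z_i$ by a procedure that does not depend on $i$.

Let $\mathrm{Gr}_Q^0$ be the part of $\mathrm{Gr}_Q$ where the total class in $\pi_1(M)$ is zero. It is locally closed in $\mathrm{Gr}_G$ and contains $\mathsf Z$ as a closed subset. Put

$$A=m_1^{-1}(\mathrm{Gr}_Q^0),\qquad \mathcal T=\mathrm{pr}_!(\mathcal S|_{\mathrm{Gr}_Q^0}).$$

For $A'\subset A$ locally closed, put $\mathcal T_{A'}=(\mathrm{pr}\circ m_1)_!\Lambda_{A'}[2d]$. Thus $\mathcal T=\mathcal T_A$.

The $Q$-orbits $\Omega_\kappa=Q\,t^\kappa$ in $\mathrm{Gr}_G^\mu$ are indexed by the $M$-dominant conjugates $\kappa$ of $\mu$. These are minuscule for $M$, so they have distinct classes in $\pi_1(M)$. The part of $A$ where the first modification lies in $\Omega_\kappa$ is therefore $A_\kappa=\Omega_\kappa\tilde\times\,\Omega_{-\kappa}$. The map

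$$(1)\qquad A_\kappa\to\mathrm{Gr}_M^\kappa\tilde\times\,\mathrm{Gr}_M^{-\kappa}$$

is an iterated affine space bundle of relative dimension $d-d^M(\kappa)$. Hence $\mathcal T_{A_\kappa}$ is the Satake sheaf of $M$ attached to $(\kappa,-\kappa)$. After a shift by $1$, it is perverse and is the intermediate extension of its restriction to $x_1\neq0$.

This property is stable under extensions, so it holds for $\mathcal T_{A'}$ whenever $A'$ is a locally closed union of strata. Morphisms between such complexes are the same as morphisms between their restrictions to $x_1\neq0$. Over $x_1\neq0$, the various $\mathcal T_{A_\kappa}$ have disjoint supports. We obtain a canonical inclusion

$$\iota:\mathcal S^M=\mathcal T_{A_\mu}\to\mathcal T .$$

It is determined over $x_1\neq0$, so the construction made with $m_2$ gives the same inclusion.

We have $\mathrm{pr}(\mathsf Z)\subset\mathsf Z^M$. Consider the composite

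$$(2)\qquad H_c^0(\mathsf Z^M,\mathcal S^M)\xrightarrow{\ \iota\ }H^0_c(\mathsf Z^M,\mathcal T)=H^0_c(\mathrm{pr}^{-1}\mathsf Z^M,\mathcal S)\to H_c^0(\mathsf Z,\mathcal S)\xrightarrow{\ \mathsf z_i\ }\Lambda .$$

We claim that it equals $\mathsf z_i^M$. By symmetry it is enough to treat $i=1$.

Let $A'\subset A$ be the closed subset where the first modification lies in the closure of $\Omega_\mu$. It contains $\mathsf Z_1$, so $\mathsf z_1$ factors through the restriction $\mathcal T\to\mathcal T_{A'}$. The composite of $\iota$ with this restriction is the map $\mathcal T_{A_\mu}\to\mathcal T_{A'}$ induced by the open inclusion $A_\mu\subset A'$, because the two maps agree over $x_1\neq0$. Hence (2) is given by the fundamental class of $\mathsf Z_1\cap A_\mu$.

Since $\xi$ is non-trivial on the centralizer of $\mu$ in $U$, we have $H't^{\pm\mu}=Ht^{\pm\mu}$. So over $x_1\neq0$, the set $\mathsf Z_1\cap A_\mu$ is the inverse image of $\mathsf Z_1^M$ under (1). This inverse image is closed in $A_\mu$ and smooth over $\mathbb A^1$, hence the equality holds over all of $\mathbb A^1$. Integration along the affine fibres gives the claim.

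Thus $\mathsf z_1=\mathsf z_2$ would imply $\mathsf z^M_1=\mathsf z^M_2$. This proves 2.2(2), and with it Proposition 2.2.1. ∎

## 3. Cohomology of shtukas

### 3.1 Reminder: the results of V. Lafforgue and Xue

We fix the following objects:

- a parahoric model $\mathcal G$ of $G$ over $C$;
- a finite subscheme $N\subset C$, with congruence subgroup $K_N\subset G(\mathbb A)$;
- a cocompact lattice $\Xi\subset Z_G(F)\backslash Z_G(\mathbb A)$;
- a place $v\notin N$ at which $\mathcal G$ is reductive.

We shrink $C^\circ$ so that it avoids $N$ and $v$, and so that over it $\mathcal G$ is the reductive group scheme used in 2.2. Put $\Gamma=\pi_1(C^\circ)$. As in [L1], automorphic forms are functions on $\mathrm{Bun}_{\mathcal G,N}(k)/\Xi$. This set contains $G(F)\backslash G(\mathbb A)/K_N\Xi$, with equality if $G$ satisfies the Hasse principle.

Write $\tau=\mathrm{id}_C\times\mathrm{Frob}$. Let $Y$ be the quotient by $\Xi$ of the stack of shtukas $\phi:{}^\tau\mathcal E\dashrightarrow\mathcal E$ with level $N$ and legs $x_1,x_2\in C^\circ$, bounded by $\mathsf G$. Let $m_i:Y_i\to Y$ be the stacks of iterated shtukas bounded by $\mathsf G_i$. The sheaf $\mathcal S$ descends to $Y$, where it equals $m_{i*}\Lambda[2d](d)$.

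The partial Frobenius morphism $\mathrm{Fr}_1:Y_2\to Y_1$ is the universal homeomorphism

$$({}^\tau\mathcal E\overset{x_2}{\dashrightarrow}\mathcal E'\overset{x_1}{\dashrightarrow}\mathcal E)\longmapsto({}^\tau\mathcal E'\overset{\mathrm{Frob}\,x_1}{\dashrightarrow}{}^\tau\mathcal E\overset{x_2}{\dashrightarrow}\mathcal E').$$

One defines $\mathrm{Fr}_2:Y_1\to Y_2$ in the same way. The operators $F_i=q^{-d/2}\mathrm{Fr}_i^*$ are commuting automorphisms of

$$\mathbb H=H^2_c(Y,\mathcal S).$$

Here compactly supported cohomology is the direct limit over quasi-compact open substacks. Let $\mathcal H^j$ be the $j$-th direct image with compact support of $\mathcal S$ on $(C^\circ)^2$, defined by the same limit. More generally, there are sheaves $\mathcal H^j_{I,W}$ on $(C^\circ)^I$ for every finite set $I$ and every representation $W$ of $({}^LG)^I$. We take the finite Galois form of ${}^LG$.

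We use the following results of [L1] and [X]. Non-split groups are treated in [L1, §12] and [X, §6]. A change of conventions can only replace $r$ by $r^*$, which does not affect Theorem 1.

- **(Sh1)** The $\mathcal H^j_{I,W}$ are functorial in $W$ and compatible with coalescence of legs. We have $\mathcal H^0_{\emptyset,1}=C_c(\mathrm{Bun}_{\mathcal G,N}(k)/\Xi)$.
- **(Sh2)** Each $\mathcal H^j_{I,W}$ is a direct limit of lisse sheaves. The monodromy and the partial Frobenius morphisms define an action of $\mathrm{Weil}(C^\circ)^I$ on its fibre ([X]).
- **(Sh3)** The Hecke-finite part $H_{I,W}$ of the fibre of $\mathcal H^0_{I,W}$ is a union of finite-dimensional continuous representations of $\Gamma^I$. The space $H_{\emptyset,1}$ is the space of cusp forms. The $\mathfrak H_\sigma$ are its generalized eigenspaces for the excursion operators, and they are compatible with all Hecke operators and with change of level. Unramified Hecke operators act on $\mathfrak H_\sigma$ by the scalars prescribed by $\sigma$ ([L1, §§8–12]).
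- **(Sh4)** Let $P(T)$ be the characteristic polynomial of the Satake parameter at $v$ on $r\oplus r^*$, viewed as a polynomial with coefficients in the spherical Hecke algebra. Then $P$ annihilates the actions of $(\mathrm{Frob}_v,1)$ and $(1,\mathrm{Frob}_v)$ on the fibre of every $\mathcal H^j$. This is the Eichler–Shimura relation ([L1, Proposition 7.1], [X]).

In particular, $\mathrm{ev}$ induces a map from $\mathcal H^0|_\Delta$ to the constant sheaf $\mathcal H^0_{\emptyset,1}$.

### 3.2 A subsheaf attached to a cusp form

**Lemma 3.2.1.** *Let $\sigma$ be tempered, let $\varphi\in\mathfrak H_\sigma$ be non-zero, and let $\rho$ be an irreducible subrepresentation of $r_\sigma^\circ$. There is a morphism $j:\rho\boxtimes\rho^*\to\mathcal H^0$, compatible with the partial Frobenius morphisms, such that on the diagonal*
$$\mathrm{ev}\,j(x\otimes y)=\langle x,y\rangle\,\varphi .$$
*The spherical Hecke algebra at $v$ acts on the image of $j$ by the same scalars as on $\varphi$.*

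*Proof.* We recall Drinfeld's construction ([L2, Remark 8.5], [LZ]). Put $\mathbf G={}^LG$ and $\mathcal M=H_{\{0\},\mathcal O(\mathbf G)}$. By (Sh1), we have $H_{I,W}=(\mathcal M\otimes W)^{\mathbf G}$. For $\gamma\in\Gamma$, the action of $(\gamma,1)$ on $(\mathcal M\otimes W\otimes W')^{\mathbf G}$ is functorial in $W'$. It therefore comes from an endomorphism $\gamma_W$ of $\mathcal M\otimes W$.

Using three legs, one sees that the matrix coefficients of all the $\gamma_W$ commute, and that $\gamma_{W\otimes W'}=\gamma_W\gamma_{W'}$. These coefficients generate a commutative $\mathbf G$-algebra $\mathcal R\subset\mathrm{End}(\mathcal M)$. They define a homomorphism $\Gamma\to\mathbf G(\mathcal R)$ which induces all the Galois actions. The algebra $\mathcal R$ commutes with the Hecke operators, and $\mathcal R^{\mathbf G}$ acts on cusp forms by excursion operators.

Put $R=\mathcal R/\mathrm{Ann}(\varphi)$, and let $\sigma_R:\Gamma\to\mathbf G(R)$ be the resulting homomorphism. Multiplication by $\varphi$ embeds $(R\otimes W)^{\mathbf G}$ in $H_{I,W}$. Since $\varphi\in\mathfrak H_\sigma$, the specialization of $\sigma_R$ at any $\Lambda$-point of $R$ has semisimplification conjugate to $\sigma$.

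Let $W$ be a faithful representation of $\mathbf G$, and let $\mathcal A$ be the image of $\Lambda[\Gamma]$ in $(R\otimes\mathrm{End}\,W)^{\mathbf G}$. By (Sh3), $\mathcal A$ is a finite-dimensional continuous representation of $\Gamma$. In particular $R$ is finitely generated. For a suitable ideal $J$ of finite codimension, $\mathcal A$ acts faithfully on $W\otimes R/J$. Hence every simple $\mathcal A$-module occurs in $W\circ\sigma$. So $\mathcal A$ is pure of weight $0$, and it is geometrically semisimple by [D, 3.4.1].

Let $\mathbf\Gamma$ be the Zariski closure of $\Gamma$ in $\mathcal A^\times$. The closure of the geometric fundamental group is a normal reductive subgroup with commutative quotient. The unipotent radical $\mathbf U$ of $\mathbf\Gamma$ meets it trivially, so $\mathbf U$ is central. Hence $\mathbf\Gamma=\mathbf L\times\mathbf U$ with $\mathbf L$ reductive. By density, $\sigma_R$ extends to a homomorphism of group schemes $\mathbf\Gamma_R\to\mathbf G_R$.

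In characteristic zero, the scheme $\underline{\mathrm{Hom}}(\mathbf L,\mathbf G)$ is a disjoint union of open $\mathbf G$-orbits [Br]. Restriction to $\mathbf L$ therefore defines an equivariant morphism $\mathrm{Spec}\,R\to\mathbf G/S$, where $S$ is the centralizer of $\sigma$. Let $\mathrm{Spec}\,R_1$ be the fibre over the origin. Then

$$(R\otimes\mathrm{End}\,r)^{\mathbf G}=(R_1\otimes\mathrm{End}\,r)^S .$$

Over $R_1$, we have $\sigma_R(\gamma)=\sigma(\gamma)u(\gamma)$. The element $u(\gamma)$ comes from the connected group $\mathbf U$, so it lies in $S_\sigma^\circ(R_1)$. Thus $1\otimes\mathrm{End}(r_\sigma^\circ)^S$ is a $\Gamma^2$-submodule of $H_{\{1,2\},r\boxtimes r^*}$ on which $\Gamma^2$ acts through $\sigma$. On this submodule, $\mathrm{ev}$ is the trace multiplied by $\varphi$.

The submodule contains the image of $\Lambda[\Gamma]$ in $\mathrm{End}(r_\sigma^\circ)$, and $\mathrm{End}(\rho)=\rho\boxtimes\rho^*$ is a factor of that image. We take for $j$ the inclusion of this factor, divided by the multiplicity of $\rho$ in $r_\sigma^\circ$. By (Sh2), it is a morphism of sheaves. ∎

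### 3.3 Lifting eigenvectors

Consider the Leray spectral sequence

$$E_2^{i,j}=H^i_c((C^\circ)^2,\mathcal H^j)\Longrightarrow H_c^{i+j}(Y,\mathcal S).$$

It is equivariant for $F_1$, $F_2$ and the Hecke operators at $v$. By (Sh2) and the Künneth formula, $E_2^{i,j}$ is filtered by subquotients of the groups $H^a_c(C^\circ,H^b_c(C^\circ,\mathcal H^j))$ with $a+b=i$. As $C^\circ$ is affine, only $a,b\in\{1,2\}$ occur. So $E_2^{i,j}=0$ unless $2\leq i\leq4$, and there is an edge map

$$\eta:\mathbb H\to H^2_c((C^\circ)^2,\mathcal H^0).$$

Put $n=\deg v$ and $\Theta=P((F_1/q)^n)\,P((F_2/q)^n)$.

**Lemma 3.3.1.** *There is a linear map $\eta':H^2_c((C^\circ)^2,\mathcal H^0)\to\mathbb H$ that commutes with $F_1$ and satisfies $\eta\eta'=\Theta^6$.*

*Proof.* The functor $H^2_c(C^\circ,-)$ takes geometric coinvariants and twists by $-1$. Hence $(F_1/q)^n$ acts as $(\mathrm{Frob}_v,1)$ on the terms with $a=2$. Similarly, $(F_2/q)^n$ acts as $(1,\mathrm{Frob}_v)$ on the terms with $b=2$. By (Sh4), $\Theta^2$ kills $E_2^{3,j}$ and $\Theta$ kills $E_2^{4,j}$. Therefore $\Theta^3$ kills the kernel and the cokernel of $\eta$.

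Given $y$, choose $x$ with $\eta(x)=\Theta^3y$, and put $\eta'(y)=\Theta^3x$. This does not depend on the choice of $x$, and it has the required properties. ∎

## 4. Special cycles

### 4.1 Definition

Embed $X$ as a locally closed orbit $Gx_0$ in a representation of $G$. Extend this representation to a vector bundle $\mathcal V$ on $C$ with an action of $\mathcal G$, in such a way that $x_0$ is a global section. Shrinking $C^\circ$, we may suppose that the embedding extends over $C^\circ$. Put $\Sigma=C-C^\circ$.

Consider the stack of pairs consisting of a shtuka $(\mathcal E,\phi)$ as in 3.1, over a scheme $T$, and a section $s$ of the associated bundle $\mathcal V_{\mathcal E}$ on $C\times T$ with $\phi({}^\tau s)=s$.

Let $w$ be a place avoided by the legs. By Lang's theorem, the restriction of the shtuka to the formal neighbourhood of $w$ amounts to a pro-étale $K_{N,w}$-torsor on $T$. The section $s$ then defines an element $s_w\in K_{N,w}\backslash\mathcal V(\mathcal O_w)$, which is constant on connected components of $T$.

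Let $\mathcal Z^\circ$ be the substack defined by the following conditions:

- $s_w\in K_{N,w}\,x_0$ for all $w\in\Sigma$;
- the restriction of $s$ to $C^\circ\times T$ takes values in $X$.

**Lemma 4.1.1.** *The substack $\mathcal Z^\circ$ is locally closed. Its closure $\mathcal Z$ is finite over $Y$. Every point of $\mathcal Z$ above the generic point of $\Delta$ belongs to $\mathcal Z^\circ$.*

*Proof.* The first condition is open and closed. It is a closed condition that $s$ take values in the closure $\overline X$ over $C^\circ$. Under these two conditions, $s$ is locally the constant section $x_0$ on the formal neighbourhood of $\Sigma\times T$. The locus in $C^\circ\times T$ where $s$ meets $\overline X-X$ is therefore closed in $C\times T$. Its image in $T$ is closed, which proves the first assertion.

For finiteness we argue as in [FYZ, §7]; see also [Y]. The stack of pairs is affine and of finite type over the stack of shtukas, so it suffices to check the valuative criterion. Let $T$ be a trait, and let $s\neq0$ be given over its generic point. Let $a$ be the order of $s$ along the special fibre of $C\times T$. Then ${}^\tau s$ has order $qa$, and $\phi$ is an isomorphism at the generic point of that fibre. Hence $a=0$, and $s$ extends by normality.

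It remains to take the quotient by $\Xi$ into account. An $F$-rational character $\chi$ of $G$ is trivial on $H'$. On $\mathcal Z^\circ$, the section $s$ trivializes the line bundle $\chi(\mathcal E)$ over $C^\circ$, with prescribed behaviour along $\Sigma$. So $\deg\chi(\mathcal E)$ is constant on $\mathcal Z$. Consequently, a quasi-compact open substack meets only finitely many $\Xi$-translates of the image of $\mathcal Z$.

Finally, consider a geometric point $z$ of $\mathcal Z$ at which $x_1=x_2=x$ is generic. Let $\mathcal D\subset C^\circ$ be the finite set of points where $s$ leaves $X$. The sets $\mathcal D$ and $\mathrm{Frob}(\mathcal D)$ have the same cardinality and agree away from $x$, so they are equal. Every point of $\mathcal D$ therefore lies above a closed point $w$ of $C^\circ$. Near $z$ the legs avoid $w$, so $s_w$ is constant there. Since $z$ is in the closure of $\mathcal Z^\circ$, we have $s_w\in X(\mathcal O_w)$. Hence $\mathcal D$ is empty. ∎

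### 4.2 Local structure

On $\mathcal Z^\circ$, the section $s$ defines a reduction $\mathcal F$ of $\mathcal E$ to $H'$ over $C^\circ\times T$. The map $\phi$ is a modification ${}^\tau\mathcal F\dashrightarrow\mathcal F$. Let $\widetilde{\mathcal Z}\to\mathcal Z^\circ$ be the torsor of trivializations of ${}^\tau\mathcal F$ on a sufficiently large infinitesimal neighbourhood of the legs. We obtain a diagram

$$(1)\qquad\mathcal Z^\circ\longleftarrow\widetilde{\mathcal Z}\longrightarrow\mathsf G\cap\mathrm{Gr}_{H'} ,$$

which is compatible with $\mathcal S$ and with the maps $m_i$.

**Lemma 4.2.1.** *Both arrows of (1) are smooth, of the same relative dimension.*

*Proof.* This is the usual argument for local models [L1, §2]. Let $T\subset T'$ be a square-zero thickening. The Frobenius of $T'$ factors through $T$. So a $T$-point of $\mathcal Z^\circ$ determines an extension of $({}^\tau\mathcal E,{}^\tau s)$ to $T'$, and this extension is the Frobenius pullback of any lift of $(\mathcal E,s)$. Lifting the point therefore amounts to lifting the legs and the bounded modification of a given $H'$-torsor. The level structure lifts uniquely.

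It follows that lifts of a point of $\widetilde{\mathcal Z}$ above a given lift in $\mathsf G\cap\mathrm{Gr}_{H'}$ correspond exactly to lifts of the trivialization. This proves the lemma. ∎

Let $Z\subset\mathcal Z$ be the closure of the locus in $\mathcal Z^\circ$ where $x_1\neq x_2$ and the modification has type $O^+\times O^-$. Let $Z_i$ be the closure of the same locus in $Z\times_YY_i$. Over $\mathcal Z^\circ$, these correspond to $\mathsf Z$ and $\mathsf Z_i$ through (1). They have dimension $d+1$. As in 2.2, they define classes

$$z_i\in H^2_c(Z,\mathcal S)^* .$$

Since $Z\to Y$ is finite, we may also regard $z_1$ and $z_2$ as linear forms on $\mathbb H$.

### 4.3 Two formulas

**Proposition 4.3.1.** *We have $z_2\circ F_1=q^{1/2}z_1$ on $\mathbb H$.*

*Proof.* Let $Z_i^\circ\subset Z_i$ be the dense open substack where $s$ defines reductions to $H'$ of $\mathcal E$ and of the intermediate bundle, with modifications of types $O^\pm$. The morphism $\mathrm{Fr}_1$ lifts to a morphism $Z_2^\circ\to Z_1^\circ$.

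Take a point ${}^\tau\mathcal F'\dashrightarrow\mathcal F''\dashrightarrow\mathcal F'$ of $Z_1^\circ$. Its inverse image consists of the modifications of $\mathcal F'$ of type $O^+$, at a variable point, whose Frobenius pullback is the first arrow. Thus $Z_2^\circ\to Z_1^\circ$ is a base change of the relative Frobenius of a smooth morphism of relative dimension $e+1$. It is finite and flat of degree $q^{e+1}$. Hence $z_2\circ F_1=q^{e+1-d/2}z_1$, and we conclude by 1.2(1). ∎

For a compactly supported function $\varphi$, put

$$\mathcal P'(\varphi)=\int_{H'(F)\backslash H'(\mathbb A)}\varphi(h)\,dh ,$$

where $K_N\cap H'(\mathbb A)$ has volume $1$. Let $\delta$ be the composite

$$H^2_c((C^\circ)^2,\mathcal H^0)\to H^2_c(\Delta,\mathcal H^0)\xrightarrow{\ \mathrm{ev}\ }H^2_c(C^\circ,\Lambda)\otimes\mathcal H^0_{\emptyset,1}\xrightarrow{\ \mathcal P'\ }\Lambda .$$

**Proposition 4.3.2.** *We have $z_1-z_2=c\,\delta\circ\eta$ on $\mathbb H$, where $c\neq0$ is the constant of Proposition 2.2.1.*

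*Proof.* The exact sequence 2.2(1) holds with $Z$ in place of $\mathsf Z$. So $z_1-z_2$ comes from a unique class $a\in H^2_c(Z_\Delta,\mathcal S)^*$.

Let $x\in\mathbb H$. By 3.3, $x$ lies in the second step of the Leray filtration. Its restriction to $Y_\Delta$ is therefore the image of $\eta(x)|_\Delta\in H^2_c(\Delta,\mathcal H^0)$. This last class comes from a quasi-compact open substack $Y'\subset Y$. Removing finitely many points of a curve does not change $H^2_c$ of a sheaf. Hence $x|_{Y_\Delta}$ comes from $H^2_c(Y'|_{\Delta'},\mathcal S)$ for every dense open subset $\Delta'\subset\Delta$.

By Lemma 4.1.1, we can choose $\Delta'$ so that the part of $Z$ above $Y'|_{\Delta'}$ is contained in $\mathcal Z^\circ$. It is thus enough to compute $a$ on $Z_\Delta\cap\mathcal Z^\circ$.

There we use 4.2(1). By Lemma 4.2.1, the estimate of Lemma 2.1.1 holds for the strata of $Z_\Delta\cap\mathcal Z^\circ$, in relative dimension over $\Delta$. So $a$ vanishes on the summands of $\mathcal S$ with $\nu\neq0$. On the remaining summand it is a locally constant linear form. The classes $z_i$ and $\mathsf z_i$ have the same pullback to $\widetilde{\mathcal Z}$, and by uniqueness so do $a$ and $\mathsf a$. By Proposition 2.2.1, $a$ is $c\cdot\mathrm{ev}$ followed by the fundamental class of the locus where $\phi$ is an isomorphism.

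This locus is the product of $\Delta$ with the groupoid of pairs $(\mathcal E,s)$ defined over $k$ and satisfying the conditions of 4.1. Such a pair defines an $H'$-torsor over $F$. The torsor is trivial at the places of $\Sigma$ by definition, and at the other places by Lang's theorem. By (H3), it is trivial. The groupoid is therefore $H'(F)\backslash H'(\mathbb A)/(K_N\cap H'(\mathbb A))$, and summation over it is $\mathcal P'$. ∎

## 5. Proof of Theorem 1

Suppose that $\mathcal P$ is non-zero on $\mathfrak H_\sigma$. Integrating first over $H'$ and translating, we find $\varphi\in\mathfrak H_\sigma$ with $\mathcal P'(\varphi)\neq0$. Choose the data of 3.1 so that $\varphi$ is invariant under $K_N\Xi$.

Suppose that $L(1/2,r_\sigma^\circ)=0$. By Grothendieck's formula, there is an irreducible $\rho\subset r_\sigma^\circ$ such that $q^{1/2}$ is a Frobenius eigenvalue on the image of

$$H^1_c(C^\circ,\rho)\to H^1(C^\circ,\rho).$$

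The kernel of this map has weights at most $0$ by [D, 1.8.1]. So there is an eigenvector $m\in H^1_c(C^\circ,\rho)$, with eigenvalue $q^{1/2}$, whose image is non-zero. Let $L\subset H^1_c(C^\circ,\rho^*)$ be the generalized eigenspace for $q^{1/2}$. By Poincaré duality, there is $m'\in L$ such that $m\cup m'\neq0$ in $H^2_c(C^\circ,\Lambda)$.

Let $j$ be given by Lemma 3.2.1. Specialize $P$ at the Hecke eigenvalues of $\varphi$. As $\sigma$ is tempered, the roots of this polynomial have absolute value $1$, so $P(q^{-n/2})\neq0$. The operator $\Theta$, specialized in this way, is therefore invertible on $m\otimes L$. Choose $m''\in L$ with $\Theta^6(m\otimes m'')=m\otimes m'$, and put

$$x=\eta'\big(j_*(m\otimes m'')\big)\in\mathbb H .$$

By Lemma 3.3.1,

$$F_1x=q^{1/2}x,\qquad\eta(x)=j_*(m\otimes m').$$

The first equality and Proposition 4.3.1 give $z_1(x)=z_2(x)$. The second equality, Proposition 4.3.2 and Lemma 3.2.1 give

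$$z_1(x)-z_2(x)=c\,(m\cup m')\,\mathcal P'(\varphi)\neq0 .$$

This contradiction shows that $L(1/2,r^\circ_\sigma)\neq0$. The last assertion of the theorem follows from 1.2. ∎

## 6. Local root numbers

### 6.1 The split models of trilinear type

In this section $p$ is odd and $G$ is one of the six groups of Theorem 2, with its model over $k$. The representation $r$ is minuscule and symplectic.

The group $H_0$ acts simply transitively on the triples of distinct points in the flag variety $(\mathbb P^1)^3$ of $M$. Let $B_M$ be the stabilizer in $M$ of such a triple. Put $B=B_M\overline U$, where $\overline U$ is opposite to $U$, and let $T$ be the quotient torus of $B$. The multiplication map $B\times H\to G$ is an open immersion. Let $\mathbf t:BH\to T$ be the projection. Put $A=M/M_{\mathrm{der}}$.

We need two facts about the weights of $r$.

(1) The weights come in pairs $\pm\kappa$, and the sum of one weight from each pair lies in $2X_*(T)$.

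Indeed, the class of this sum modulo $2X_*(T)$ does not depend on the choices. In the usual coordinates, suitable choices give $6e_1$, $8e_1$, $8e_1$ and $10\varpi_7$ for the first four groups. For the last two, they give $8$ times the minuscule coweight of $PGL_2$.

(2) The weights with trivial image in $X_*(A)$ are the eight weights $\frac12(\pm\alpha_1^\vee\pm\alpha_2^\vee\pm\alpha_3^\vee)$.

Indeed, such a weight has the form $\sum c_i\alpha_i^\vee$ with $2c_i\in\{0,\pm1\}$, and it has the same length as $\mu$.

**Lemma 6.1.1.** *If $\gamma\in G(\bar k)$ satisfies $\mathbf t(g\gamma)=\mathbf t(g)$ for generic $g$, then $\gamma\in H$.*

*Proof.* Let $\chi$ be the determinant of $M$ on $\mathfrak u$. The function $\chi\circ\mathbf t$ extends to a regular function on $G$, whose non-vanishing locus is $\overline UQ$. So $\gamma$ stabilizes $\overline UQ$ on the right. This stabilizer is a parabolic subgroup containing $Q$, and its image in $G/Q$ lies in an affine cell. Hence it is $Q$, and we may suppose that $\gamma\in M$.

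For $m\in M$, let $(m_1,m_2,m_3)$ be matrices representing its image in $PGL_2^3$. In suitable coordinates, let $w_i$ be the bottom row of $m_i$. Up to a constant and inversion, $\alpha_1(\mathbf t(m))$ is

$$\frac{\det(w_1,w_2)\det(w_1,w_3)}{\det(w_2,w_3)\det m_1}.$$

Thus $\gamma$ preserves the divisor $\det(w_2,w_3)=0$, which forces $\gamma_2=\gamma_3$ in $PGL_2$. By symmetry, $\gamma=zh$ with $z\in Z(M)$ and $h\in H_0$. Then $\mathbf t(m\gamma)=\mathbf t(m)z$, so $z=1$. ∎

### 6.2 Globalization

Let $\pi$ and $D$ be as in Theorem 2. Take $F=k(t)$, with the places $v_0=0$ and $v_1=\infty$. Choose $\psi$ unramified outside $v_0$. The hypothesis on $\pi$ does not depend on the additive character, as one sees by conjugating by $Z(M)$.

If $D$ is split, we take the split model over $F$ and put $\Sigma_0=\{v_0\}$. Otherwise we twist by the quaternion algebra ramified exactly at $\Sigma_0=\{v_0,v_1\}$. We write $G$ and $H$ for the resulting groups over $F$. Outside $\Sigma_0$, we give them the integral structures coming from a maximal order.

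In the non-split case, fix a character $\theta_1$ of $A(F_{v_1})$ of $p$-power order with the following property: $\theta_1\circ\kappa$ is ramified for every weight $\kappa$ of $r$ whose image in $X_*(A)$ is non-zero. Such a character exists, because the group of principal units is an infinite product of copies of $\mathbb Z_p$. We view $\theta_1$ as a character of the minimal Levi subgroup $M(F_{v_1})$.

The next lemma is a variant of the Poincaré series constructions of [P] and [GLo], with more control at the auxiliary place.

**Lemma 6.2.1.** *There are a place $u\notin\Sigma_0$ and a cuspidal representation $\Pi$, contained in some $\mathfrak H_\sigma$, such that $\mathcal P$ is non-zero on $\Pi$ and:*

1. *$\Pi_{v_0}\simeq\pi$;*
2. *in the non-split case, $\Pi_{v_1}$ lies in the Bernstein block of $(M,\theta_1)$;*
3. *$\Pi_u$ is a subquotient of a tame principal series whose character $\theta$ of $T(k_u)$ has trivial stabilizer in the Weyl group;*
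4. *$\Pi_w$ is spherical at all other places.*

*Proof.* For $f_w\in C_c^\infty(G(F_w))$, put

$$\Phi_w(g)=\int_{H(F_w)}f_w(gh)\,\psi(\xi(h))^{-1}dh .$$

Suppose that a Bernstein block contains a representation $\pi'$ with a non-zero $(H,\psi\circ\xi)$-equivariant linear form $l$. Then there is $f_w$ in this block, for right translation, with $\Phi_w(1)\neq0$. Otherwise, by left translation, $\Phi_w$ would vanish identically for all $f_w$ in the block. The integrals $\int f_w(g)\,l(\pi'(g^{-1})y)\,dg$ would then vanish for all such $f_w$ and all vectors $y$, which is absurd.

We choose $f_{v_0}$ in this way in the block of $\pi$. In the non-split case, we do the same at $v_1$ with $\pi'=\mathrm{Ind}_{M\overline U}^G\theta_1$. This representation has a suitable linear form. Indeed, the functions supported in the open cell give a copy of the trivial representation of $H_0(F_{v_1})$ inside the twisted Jacquet module, and $H_0(F_{v_1})$ is compact.

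At the remaining places, start with the characteristic function of $G(\mathcal O_w)$. The Poincaré series $P_f(g)=\sum_{\gamma\in G(F)}f(\gamma g)$ is cuspidal, and

$$\mathcal P(P_f)=\sum_{\gamma\in G(F)/H(F)}c_\gamma,\qquad c_\gamma=\prod_w\Phi_w(\gamma).$$

Let $I$ be a set of representatives of the cosets with $c_\gamma\neq0$. It is finite, and we may suppose that it contains $1$.

Let $u$ be a place of large degree, with residue field $k_u$. The elements of $I$ are integral at $u$, and those different from $1$ do not reduce into $H$. Consider the conditions

$$g\gamma\in BH\ \ (\gamma\in I),\qquad\mathbf t(g\gamma)\neq\mathbf t(g)\ \ (\gamma\in I-\{1\}).$$

By Lemma 6.1.1, they define a non-empty open subset of $G_{k_u}$. Its complement has degree bounded independently of $u$. So for large $u$ it has a point $g\in G(k_u)$.

For a character $\theta$ of $T(k_u)$, let $f_u$ be the function supported on $G(\mathcal O_u)$ that takes the value $\theta(\mathbf t(g\bar y))$ at $y$ if $g\bar y\in B(k_u)$, and $0$ otherwise. With this new $f_u$, the period of $P_f$ is a positive multiple of

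$$\sum_{\gamma\in I}c_\gamma\,\theta(\mathbf t(g\gamma)).$$

This is the Fourier transform of a non-zero function on $T(k_u)$ supported on at most $|I|$ points. By the uncertainty principle for finite abelian groups, it is non-zero for a proportion at least $1/|I|$ of the characters $\theta$. The proportion of characters with non-trivial stabilizer tends to $0$ as $\deg u$ grows. We can therefore choose $\theta$ with trivial stabilizer and $\mathcal P(P_f)\neq0$.

Decompose $P_f$ along the spaces $\mathfrak H_\sigma$, and then into irreducible representations. Take for $\Pi$ a component on which the period of the projection of $P_f$ is non-zero. Each $\Pi_w$ is a quotient of the representation generated by $f_w$. At $u$, that representation lies in the compact induction of $\theta$ from an Iwahori subgroup. The four properties follow. ∎

### 6.3 Proof of Theorem 2

By [GL, Théorèmes 0.1 and 8.1], the semisimplification of $\sigma$ at a place $w$ is $\sigma_{\Pi_w}$, and local parameters are compatible with parabolic induction. They are also compatible with class field theory, twists by characters, products, and homomorphisms inducing an isomorphism of adjoint groups ([FS, Theorem I.9.6] together with [LH]).

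The cuspidal support of $\Pi_u$ is a character of $T(F_u)$ extending $\theta$. Since $\Pi_u$ is unitary, this character is conjugate under the Weyl group to its hermitian dual. The conjugating element fixes $\theta$, so it is trivial, and the character is unitary.

By [LL, Théorème VII.6], each irreducible constituent of $\sigma$ in a faithful representation is pure of some real weight. Its determinant is unitary at $u$, so this weight is $0$. Hence $\sigma$ is tempered. Moreover $\theta\circ\alpha^\vee\neq1$ for every root $\alpha$. So the connected centralizer of the inertia at $u$ is contained in a maximal torus, and $S_\sigma^\circ$ is a torus.

Decomposing under this torus gives $r_\sigma=r_\sigma^\circ\oplus R\oplus R^*$. The global root number of $R\oplus R^*$ is $1$. The representation $r_\sigma^\circ$ is self-dual, and its $L$-function is regular at $1/2$ by purity and non-zero there by Theorem 1. Its root number is therefore $1$ as well.

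By purity, the local $L$-factors are regular at $1/2$. Each local root number thus equals the value at $1/2$ of the gamma factor, which depends only on the semisimplification. The product formula [La] now gives

$$(1)\qquad\prod_w\epsilon(\Pi_w)=1 .$$

We compute the factors at the places other than $v_0$.

- At a spherical place, $r_\sigma$ is unramified and tempered, so the factor is $1$.
- At $u$, the semisimplification of $r_\sigma$ is a sum of pairs of mutually inverse unitary characters. The factor is $\prod\theta(\kappa(-1))$, where $\kappa$ runs over one weight from each pair. It equals $1$ by 6.1(1).
- Consider $v_1$ in the non-split case. The trivial representation of $PD^\times$ has parameter $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$, by local–global compatibility for the constant function on the anisotropic global group. So the parameter of $\Pi_{v_1}$ is the product of $(\alpha_1+\alpha_2+\alpha_3)(|\cdot|^{1/2})$ with the parameter of an unramified twist of $\theta_1$. By 6.1(2), its composite with $r$ has the form
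$$(|\cdot|^{1/2}\oplus|\cdot|^{-1/2})^{\otimes3}\oplus R_1\oplus R_1^* .$$
Here $R_1$ is a sum of ramified characters that have odd order on the units, so $R_1\oplus R_1^*$ contributes $\det R_1(-1)=1$. The first summand is the semisimplification of $\mathrm{St}_4\oplus\mathrm{St}_2\oplus\mathrm{St}_2$, where $\mathrm{St}_n$ is the Steinberg parameter of dimension $n$. Each of these three has root number $-1$. The factor at $v_1$ is therefore $-1$.

Substituting in (1), we obtain $\epsilon(\pi)=1$ if $D$ is split, and $\epsilon(\pi)=-1$ otherwise. ∎
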